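# Rigidity of the Period Torsor

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, up to isomorphism, de Rham cohomology is the only fibre functor on the motives of abelian varieties that varies algebraically in families. This characterizes their period torsor, including its CM part. For families with connection we prove a similar theorem for all mixed motives.

**Contents.** Introduction. 1. Preliminaries. 2. Periods of abelian varieties. 3. Periods of arbitrary varieties. References.

## Introduction

Let $\mathsf{AV}(\mathbb Q)$ be the category of motives generated by the abelian varieties and the zero-dimensional varieties over $\mathbb Q$, and let $G^{\mathsf{AV}}$ be the automorphism group of its Betti fibre functor. Fibre functors over $\mathbb Q$ correspond to $G^{\mathsf{AV}}$-torsors, and de Rham cohomology corresponds to the period torsor $P^{\mathsf{AV}}$. Milne (2004) studied how this torsor can be recognized among all the others. He divided the question along the maps
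$$P^{\mathsf{AV}}\to P^{\mathsf{CM}}\to P^{\mathsf{Art}}$$
to the period torsors of CM motives and of Artin motives.

He proved that the first map is determined by its localizations (ibid. 3.13). For the second, a vanishing theorem of Wintenberger (1990) gives uniqueness when the reflex fields lie in a fixed, sufficiently large, number field. In the limit, however, there are uncountably many candidates (Milne 2004, 2.24). Milne left open the problem of singling out the right one (ibid. 2.26), and he expected that local conditions would not suffice (ibid. 3.32). His theorem for all motives (ibid. 1.22) is again relative to $P^{\mathsf{CM}}$, and it assumes that the kernel of the map between the two motivic Galois groups is simply connected.

We solve the problem by using the fact that the de Rham cohomology groups of a family of varieties form an algebraic vector bundle on the base. Call a fibre functor *algebraic* if it is defined on families of motives, takes values in vector bundles, and commutes with base change. Our main results are the following.

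- On abelian motives there are exactly two algebraic fibre functors up to isomorphism, de Rham cohomology and Hodge cohomology (Theorem 2.4).
- Up to isomorphism, $P^{\mathsf{AV}}$ is the only $G^{\mathsf{AV}}$-torsor that comes from an algebraic fibre functor. Among Milne's uncountably many classes, that of $P^{\mathsf{CM}}\to P^{\mathsf{Art}}$ is the only one that does so (Theorem 2.11).

No filtration, connection, comparison isomorphism or local condition is assumed, and no type of abelian variety is excluded.

In §1 we prove the analytic statement on which this rests. An algebraic fibre functor gives a holomorphic vector bundle on Siegel space with an action of the abstract group $\mathrm{Sp}_{2g}(\mathbb Q)$, and we show that the action is automatically continuous. The proof linearizes the action of the stabilizer of one CM point, using a small divisor estimate and Kazhdan's property (T). It then passes from the stabilizer to the unipotent elements by means of the four squares theorem.

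In §2 we deduce that an algebraic fibre functor agrees with de Rham or Hodge cohomology on $H^1$. The deformation argument of Deligne (1982), as simplified by André (1992), shows that the agreement respects all Hodge classes.

In §3 we turn to arbitrary varieties. Here we assume that the bundles carry connections, and we use mixed motives. We prove that a fibre functor on Nori's motives that has a nondegenerate Gauss–Manin connection is isomorphic to de Rham cohomology (Theorem 3.4). This requires no hypothesis on the motivic Galois group.

Our theorems do not give an explicit cocycle for $P^{\mathsf{CM}}$. They are independent of the transcendence theorem announced in OpenAI 2026 (see Xiang 2026 for an account of its use), which concerns the position of the period point on the torsor.

### Notations and conventions

Throughout, $k$ is a subfield of $\mathbb C$, countable in §2, and $k^{\mathrm{al}}$ is its algebraic closure in $\mathbb C$. A *base* is a smooth separated scheme of finite type over $k$, not necessarily geometrically connected. Tensor functors are $\mathbb Q$-linear. A quasi-isogeny is an isomorphism in the category of abelian varieties up to isogeny. Numbered references to Milne 2004 are to the arXiv version.

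## 1. Preliminaries

### Small divisors

Let $u=(3+4i)/5$, and let $q$ be $u^2$ or $u^{-2}$. Then $|q|=1$, and $q$ is not a root of unity because it is not an algebraic integer.

**Lemma 1.1.** *There is a $c>0$ such that $\prod_{j=1}^n|1-q^j|\ge c^n$ for all $n\geq 1$.*

*Proof.* We have Euler's identity of formal power series
$$\sum_{n\ge0}\frac{t^n}{(1-q)\cdots(1-q^n)}=\exp\sum_{n\ge1}\frac{t^n}{n(1-q^n)},$$
since both sides satisfy $F(0)=1$ and $F(qt)=(1-t)F(t)$. As $25^n(1-q^n)$ is a nonzero Gaussian integer, the right side converges for $|t|<1/25$. Hence the coefficients on the left grow at most exponentially. ∎

**Lemma 1.2.** *Let $A(z)$ be a germ at $0\in\mathbb C^d$ of a holomorphic $r\times r$ matrix, with $A(0)$ diagonal and its diagonal entries in $\{u,u^{-1}\}$. Let $T$ act on $\mathbb C[[z]]^r$ by*
$$(Ts)(z)=A(z)s(qz),$$
*and let $W$ be the sum of the generalized eigenspaces of $T$ for $u$ and $u^{-1}$. Then $W$ is finite-dimensional, it consists of convergent series, and $s\mapsto s(0)$ maps it onto $\mathbb C^r$.*

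*Proof.* A subscript $n$ will denote the homogeneous part of degree $n$. Let $\alpha\in\{u,u^{-1}\}$. For $n\ge2$, the diagonal entries of $q^nA_0-\alpha$ have absolute value at least
$$\delta_n=\min_{|j-n|\le1}|1-q^j|>0.$$
So $T-\alpha$ is bijective on the series of order $\ge2$. Its generalized kernel therefore maps isomorphically onto its generalized kernel on the finite-dimensional space of $1$-jets. This gives the first and last assertions.

For convergence, it suffices to show that $s$ converges whenever $f=(T-\alpha)s$ does. Use the supremum norm on the unit ball. After rescaling $z$, we may suppose that $\|A_j\|\le1$ and $\|f_j\|\le1$ for $j\ge1$. Put $\sigma_n=1+\sum_{j\le n}\|s_j\|$. From
$$(q^nA_0-\alpha)s_n=f_n-\sum_{j=1}^nq^{n-j}A_js_{n-j}$$
we get $\|s_n\|\le\delta_n^{-1}\sigma_{n-1}$, and so $\sigma_n\le3\delta_n^{-1}\sigma_{n-1}$, for $n\ge2$. Because $|1-q^j|\le2$,
$$\delta_n\ge\tfrac14\,|1-q^{n-1}|\,|1-q^n|\,|1-q^{n+1}|.$$
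Lemma 1.1 now shows that $\sigma_n$ grows at most exponentially. ∎

**Notes.** This use of Euler's identity goes back to Hardy and Littlewood 1946.

### Rational orthogonal groups

Let $O_g$ be the orthogonal group over $\mathbb Q$ of $x_1^2+\dots+x_g^2$.

**Lemma 1.3.** *Let $g\ge8$, and let $W$ be a finite-dimensional complex representation of the abstract group $O_g(\mathbb Q)$. If $W$ has a stable filtration whose quotients extend to continuous representations of $O_g(\mathbb R)$, then $W$ extends to a continuous representation of $O_g(\mathbb R)$.*

*Proof.* The quotients are unitary. The filtration will therefore split if $H^1(O_g(\mathbb Q),M)=0$ for every finite-dimensional unitary $M$, that is, if every isometric affine action on $M$ has a fixed point.

For $N>1$, the group $O_g(\mathbb Z[1/N])$ is a lattice in $\prod_{p|N}O_g(\mathbb Q_p)$. The form has Witt index at least $(g-4)/2\ge2$ over each $\mathbb Q_p$. Hence the lattice has property (T), and so it has a fixed point (Bekka, de la Harpe and Valette 2008, 1.6.1, 1.7.1, 2.12.4). The fixed sets of the groups $O_g(\mathbb Z[1/n!])$ form a decreasing sequence of nonempty affine subspaces of $M$, which must become constant. ∎

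### Equivariant bundles on Siegel space

**1.4.** Let $G=\mathrm{Sp}_{2g}$ act on the Siegel upper half space $X$. The stabilizer of $o=iI$ is the group of real points of the unitary group $K$ of $\mathbb Q(i)^g$. It acts linearly on the coordinates $z=(Z-i)(Z+i)^{-1}$, and the central element $u\in K(\mathbb Q)$ multiplies $z$ by $u^{\pm2}$. By a *ball* we mean an open $K(\mathbb R)$-stable ball about $o$ in these coordinates. The subgroup $O_g\subset K$ acts by $Z\mapsto rZr^t$. For a symmetric matrix $b$, let $n(b)\in G$ be the translation $Z\mapsto Z+b$.

An *equivariant bundle* is a holomorphic vector bundle on $X$ with an action of $G(\mathbb Q)$ by holomorphic bundle automorphisms covering its action on $X$. No continuity in the group variable is required. One example is the relative de Rham cohomology $\mathcal H=X\times\mathbb C^{2g}$ of the universal abelian variety. Another is the graded bundle $\operatorname{gr}\mathcal H=\mathcal H^{1,0}\oplus\mathcal H^{0,1}$ of its Hodge filtration.

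**Proposition 1.5.** *Let $g\ge8$, and let $\mathcal E$ be an equivariant bundle whose fibre $\mathcal E_o$ is isomorphic to $\mathcal H_o$ as a representation of $K(\mathbb Q)$. Then the action of $G(\mathbb Q)$ on $\mathcal E$ extends to a continuous action of $G(\mathbb R)$ by holomorphic automorphisms.*

*Proof.* As $X$ is Stein and contractible, we may trivialize $\mathcal E$. The action is then given by a factor of automorphy $J(\gamma,x)$, holomorphic in $x$.

*Step 1: the orthogonal group.* Apply Lemma 1.2 to the action of $u$ on the formal sections of $\mathcal E$ at $o$. We obtain a finite-dimensional space $W$ of holomorphic sections that generate $\mathcal E$ over some ball $B$. It is stable under $K(\mathbb Q)$ because $u$ is central.

Filter $W$ by the order of vanishing at $o$. The quotients embed in the continuous representations $\operatorname{Sym}^n(T_o^*X)\otimes\mathcal E_o$ of $O_g(\mathbb R)$, and they are stable under $O_g(\mathbb R)$ because $O_g(\mathbb Q)$ is dense in it. By Lemma 1.3, the action on $W$ extends continuously to $O_g(\mathbb R)$. By density again, the kernel of $B\times W\to\mathcal E|B$ is stable. Thus the action of $O_g(\mathbb Q)$ on $\mathcal E|B$ extends to a continuous action of $O_g(\mathbb R)$.

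*Step 2: one root group.* Let $e_1,\dots,e_g$ be the standard basis of $\mathbb Q^g$. For $w\perp e_1$ put
$$\phi(w)=n\big(\varepsilon(e_1w^t+we_1^t)\big),$$
so that $\phi(w+w')=\phi(w)\phi(w')$. Choose balls $B'\subset B''\subset B$ and a rational $\varepsilon>0$ such that $\phi(\pm e_2)$ map $B'$ into $B''$ and $B''$ into $B$.

Call a sequence $\gamma_m$ in $G(\mathbb Q)$ *small* if $\gamma_m\to1$ in $G(\mathbb R)$ and $J(\gamma_m,\cdot)\to1$ locally uniformly on $B'$. Termwise products and inverses of small sequences are small. So are their conjugates by a fixed element of $K(\mathbb Q)$.

We claim that $\phi(t_me_2)$ is small whenever $t_m\to0$ in $\mathbb Q$. We may assume that $|t_m|<1$. By the four squares theorem there are rational vectors $v_m\in\langle e_3,\dots,e_6\rangle$ with $|v_m|^2=1-t_m^2/4$. Then
$$w_m^\pm=v_m\pm\tfrac12t_me_2$$
are rational unit vectors, and $t_me_2=w_m^+-w_m^-$.

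For a unit vector $w\ne e_2$ orthogonal to $e_1$, let $r(w)$ be the reflection that exchanges $w$ and $e_2$. It fixes $e_1$, depends continuously on $w$, and is rational when $w$ is. We have $\phi(\pm w)=r(w)\phi(\pm e_2)r(w)$, and so
$$\phi(t_me_2)=r(w_m^-)\,\phi(-e_2)\,r(w_m^-)\cdot r(w_m^+)\,\phi(e_2)\,r(w_m^+).\tag{1}$$
When the factors on the right are applied successively to $\mathcal E|B'$, we never leave $\mathcal E|B$. Every subsequence has a further subsequence along which $v_m$ converges to a unit vector $v\perp e_1,e_2$. By Step 1, the action of (1) on $\mathcal E|B'$ then converges locally uniformly to
$$r(v)\phi(-e_2)r(v)\cdot r(v)\phi(e_2)r(v)=\mathrm{id}.$$
This proves the claim.

*Step 3: the whole group.* The group $t\mapsto\phi(te_2)$ is a short root group for the diagonal torus. The Weyl group has representatives in $K(\mathbb Q)$, so the claim holds for every short root group.

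In a long root group, the element with parameter $2st$ is the commutator of elements with parameters $\pm s$ and $t$ in two short root groups. A null sequence of rational numbers is a termwise product of two null sequences. Hence the claim holds for every root group. The identity
$$\begin{pmatrix}1&s\\0&1\end{pmatrix}\begin{pmatrix}1&0\\t&1\end{pmatrix}=\begin{pmatrix}1&0\\t/d&1\end{pmatrix}\begin{pmatrix}d&0\\0&1/d\end{pmatrix}\begin{pmatrix}1&s/d\\0&1\end{pmatrix},\qquad d=1+st,$$
shows next that sequences tending to $1$ in the diagonal torus are small. Using the big cell, we find that every sequence in $G(\mathbb Q)$ tending to $1$ is small.

Let $\gamma_m\to1$ and $\gamma\in G(\mathbb Q)$. Applying this to $\gamma^{-1}\gamma_m\gamma$, we see that $J(\gamma_m,\cdot)\to1$ locally uniformly on $\gamma B'$. These open sets cover $X$. Finally, suppose that $\gamma_m$ converges in $G(\mathbb R)$. The relation
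$$J(\gamma_m,x)=J(\gamma_m\gamma_n^{-1},\gamma_nx)\,J(\gamma_n,x)$$
shows that $J(\gamma_m,\cdot)$ is locally uniformly Cauchy. The limits define a continuous factor of automorphy for $G(\mathbb R)$, holomorphic in $x$. ∎

**Theorem 1.6.** *An equivariant bundle as in Proposition 1.5 is isomorphic to exactly one of $\mathcal H$ and $\operatorname{gr}\mathcal H$. The algebras of equivariant endomorphisms of these two bundles are $\mathbb C$ and $\mathbb C\times\mathbb C$.*

*Proof.* The action of $G(\mathbb R)$ is real analytic (Bochner and Montgomery 1945), and $G(\mathbb Q)$-equivariant maps between such bundles are $G(\mathbb R)$-equivariant. Taking the fibre at $o$ identifies homogeneous holomorphic bundles with finite-dimensional $(\mathfrak q,K(\mathbb R))$-modules, where $\mathfrak q=\mathfrak k_{\mathbb C}\oplus\mathfrak n$ is the parabolic subalgebra fixing $o$ (Tirao and Wolf 1970).

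As representations of $K(\mathbb R)$, we have $\mathcal E_o=U\oplus U^\vee$ and $\mathfrak n=\operatorname{Sym}^2U$, with $U$ the standard representation or its dual. The space of equivariant maps $\mathfrak n\otimes\mathcal E_o\to\mathcal E_o$ is a line, spanned by the contraction $\operatorname{Sym}^2U\otimes U^\vee\to U$. So $\mathfrak n$ acts on $\mathcal E_o$ by $\lambda$ times its action on $\mathcal H_o$, for some $\lambda\in\mathbb C$. If $\lambda=0$ we obtain $\operatorname{gr}\mathcal H$. Otherwise rescaling $U$ gives $\mathcal H$. An endomorphism is a scalar on each of $U$ and $U^\vee$, and the two scalars are forced to be equal exactly when $\lambda\ne0$. ∎

**Notes.** Homogeneous bundles give rise to the automorphic vector bundles, which carry an action of the Hecke correspondences (Milne 1990, III). Proposition 1.5 is a partial converse.

## 2. Periods of abelian varieties

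### Fibre functors in families

**2.1.** For a base $S$, let $\mathsf{AV}(S)$ be the category of motives over $S$ generated by the abelian schemes, the finite étale $S$-schemes, and the Tate object. The correspondences are the *families of Hodge classes*: the horizontal sections of relative de Rham and adelic cohomology that are absolute Hodge classes on each geometric fibre. For $S=\operatorname{Spec}k$ this is the usual semisimple Tannakian category (Deligne and Milne 1982, §6). Recall that all Hodge classes on abelian varieties are absolute Hodge classes (Deligne 1982, 2.11).

**Definition 2.2.** An *algebraic fibre functor* $\omega$ consists of tensor functors
$$\omega_S\colon\mathsf{AV}(S)\to\{\text{vector bundles on }S\},$$
one for each base $S$, and isomorphisms of tensor functors $f^*\circ\omega_S\cong\omega_T\circ f^*$, one for each $k$-morphism $f\colon T\to S$, compatible with composition. We write $\omega_k$ for the fibre functor on $\mathsf{AV}(k)$.

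Relative de Rham cohomology $\omega_{\mathrm{dR}}$ is an example. So is Hodge cohomology $\omega_{\mathrm{Hdg}}=\operatorname{gr}_F\omega_{\mathrm{dR}}$.

**2.3.** Passing to the limit over the finite extensions of $k$, we extend $\omega$ to smooth varieties over $k^{\mathrm{al}}$, compatibly with Galois conjugation. An Artin motive $M$ over $k$ becomes trivial over $k^{\mathrm{al}}$, and so
$$\omega_k(M)=\big(\operatorname{Hom}(\mathbf 1,M_{k^{\mathrm{al}}})\otimes_{\mathbb Q}k^{\mathrm{al}}\big)^{\operatorname{Gal}(k^{\mathrm{al}}/k)}.$$
Thus all algebraic fibre functors agree canonically on Artin motives.

**Theorem 2.4.** *Every algebraic fibre functor is isomorphic to exactly one of $\omega_{\mathrm{dR}}$ and $\omega_{\mathrm{Hdg}}$.*

The proof occupies the next two subsections. We often use that an equality between maps of vector bundles on a base can be checked at the closed points.

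### The first cohomology group

**2.5.** Let $\omega$ be an algebraic fibre functor. For $N\ge3$, the Siegel modular variety $Y_N=\Gamma(N)\backslash X$ and its universal abelian scheme $A_N$ are defined over $k^{\mathrm{al}}$. Pulling back $\omega(h^1A_N)$ to $X$ gives a holomorphic bundle $\mathcal E_g(\omega)$, independent of $N$.

For sufficiently divisible $N'$, an element $\gamma\in G(\mathbb Q)$ defines a morphism $Y_{N'}\to Y_N$ and a quasi-isogeny $A_{N'}\to\gamma^*A_N$ over $k^{\mathrm{al}}$. These make $\mathcal E_g(\omega)$ an equivariant bundle. In particular,
$$\mathcal E_g(\omega_{\mathrm{dR}})=\mathcal H,\qquad\mathcal E_g(\omega_{\mathrm{Hdg}})=\operatorname{gr}\mathcal H.$$
The abelian variety at $o$ is $E^g$ with $E=\mathbb C/\mathbb Z[i]$, and $K(\mathbb Q)$ acts through its endomorphisms. Any two fibre functors on the Tannakian category generated by $h^1E$ become isomorphic over $\mathbb C$. Hence Theorem 1.6 applies to $\mathcal E_g(\omega)$ when $g\ge8$.

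Let $\omega'$ be a second algebraic fibre functor. Consider families of linear maps
$$\theta_A\colon\omega_S(h^1A)\to\omega'_S(h^1A),$$
indexed by the principally polarized abelian schemes $A/S$ of relative dimension $g$. Let $\Lambda_g$ be the $k$-vector space of families that commute with base change and, over $k^{\mathrm{al}}$, with all quasi-isogenies preserving the polarizations.

**Lemma 2.6.** *For $g\ge2$,*
$$\Lambda_g\otimes_k\mathbb C=\operatorname{Hom}_{G(\mathbb Q)}\big(\mathcal E_g(\omega),\mathcal E_g(\omega')\big).$$

*Proof.* By étale descent, $\omega\circ h^1$ and $\omega'\circ h^1$ are vector bundles on the smooth moduli stack $\mathcal A_g$ over $k$. A family commuting with base change is a map between these bundles. The formation of the space of such maps commutes with extension of $k$.

The boundary of the Baily–Borel compactification of $Y_N$ has codimension $g\ge2$. Hence every holomorphic section of an algebraic vector bundle on $Y_N$ is algebraic (Serre 1966). Over $\mathbb C$, therefore, our space is the space of $G(\mathbb Z)$-equivariant holomorphic maps on $X$.

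The conditions on quasi-isogenies are linear over $k^{\mathrm{al}}$ and are permuted by the Galois group, so they define a subspace rational over $k$. They express $G(\mathbb Q)$-equivariance at the points of $X$ lying over $\mathcal A_g(k^{\mathrm{al}})$, and these points are dense. ∎

**Proposition 2.7.** *For exactly one $\omega'\in\{\omega_{\mathrm{dR}},\omega_{\mathrm{Hdg}}\}$ there exist isomorphisms*
$$\theta_A\colon\omega_S(h^1A)\to\omega'_S(h^1A)\quad(A/S\text{ any abelian scheme}),\qquad\theta_0\colon\omega_k(\mathbb Q(-1))\to\omega'_k(\mathbb Q(-1)),$$
*compatible with base change, homomorphisms, and divisor classes.*

*Proof.* Let $g$ and $h$ run over the positive multiples of $8$. By Theorem 1.6 and Lemma 2.6, for each $g$ there is exactly one choice of $\omega'$ for which $\Lambda_g\otimes\mathbb C$ contains an isomorphism. The isomorphisms form a Zariski open subset, and so $\Lambda_g$ contains one. The set $I_g$ of isomorphisms in $\Lambda_g$ is a principal homogeneous space for $k^\times$ or for $k^\times\times k^\times$, according to the choice of $\omega'$.

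An element of $I_{g+h}$ commutes with the automorphism $(1,-1)$ of a product $A\times B$, where $\dim A=g$ and $\dim B=h$. It therefore restricts to an isomorphism on $h^1A$. The restriction depends algebraically on $B$, and is unchanged when $B$ is moved by a quasi-isogeny preserving the polarization. The orbits of $\mathrm{Sp}_{2h}(\mathbb Q)$ are dense, so it is independent of $B$.

It follows that $\omega'$ does not depend on $g$, and that we have transitive restriction maps $I_{g+h}\to I_g$. These are maps of principal homogeneous spaces, hence bijective. Choose a compatible system of elements of the $I_g$. Then $\theta_{A\times B}=\theta_A\oplus\theta_B$.

Let $f\colon A\to B$ be a homomorphism of principally polarized abelian varieties of dimensions $g$ and $h$ over $k^{\mathrm{al}}$. The orthogonal reflection of $A\times B$ in the graph of $f$ is a quasi-isogeny preserving the polarization. Its $(-1)$-eigenspace in $h^1A\oplus h^1B$ is the graph of $-f^*$. As $\theta_A\oplus\theta_B$ commutes with the reflection, $\theta$ commutes with $f^*$.

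An arbitrary abelian scheme $A$ over a base is polarizable. By Zarhin's trick, $(A\times A^\vee)^4$ has a principal polarization, and its dimension is a multiple of $8$. By the last paragraph, $\theta$ restricts to an isomorphism $\theta_A$ on the summand $h^1A$. For the same reason, $\theta_A$ is independent of the choices and commutes with homomorphisms and base change.

The universal principal polarization is a morphism $\psi\colon\mathbb Q(-1)\to\bigwedge^2h^1A$. Both $\theta\circ\omega(\psi)$ and $\omega'(\psi)$ give nonzero invariant sections of $\bigwedge^2\mathcal E_g(\omega')$. An invariant section is determined by its value at $o$, and the $K(\mathbb Q)$-invariants in $\bigwedge^2(U\oplus U^\vee)$ form a line. Hence
$$\theta\circ\omega(\psi)=\omega'(\psi)\circ\theta_0$$
for a unique isomorphism $\theta_0$. It is defined over $k$, and restriction to products shows that it is independent of $g$. Every divisor class on an abelian variety is a rational combination of pull-backs of such classes $\psi$ by homomorphisms. So $\theta$ respects all divisor classes. ∎

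### Hodge classes

**2.8.** We use three facts from the proof of Deligne's theorem.

(a) A Hodge class on an abelian variety belongs to a family of Hodge classes on an abelian scheme over a connected Shimura variety of Hodge type. The fibres of CM-type are dense (Deligne 1982, §6).

(b) A Hodge class on an abelian variety of CM-type is a sum of pull-backs, by homomorphisms, of Weil classes on abelian varieties that are of CM-type and of split Weil type (André 1992).

(c) A Weil class on an abelian variety of split Weil type belongs to a family of Hodge classes on an abelian scheme over a connected Shimura variety of PEL-type. One fibre is isogenous to a power of an elliptic curve, which may be taken to be defined over $\mathbb Q$ (Deligne 1982, 4.8 and its proof).

In (c), the fibres isogenous to the distinguished one are dense, by real approximation. The Shimura varieties in (a) and (c), the families on them, and their maps to Siegel modular varieties are all defined over $k^{\mathrm{al}}$. The last maps have finite fibres. Therefore a point whose abelian variety is defined over $k^{\mathrm{al}}$ is a $k^{\mathrm{al}}$-point.

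A Hodge class $t$ of codimension $r$ on an abelian variety $A$ over $k^{\mathrm{al}}$ is a morphism $\mathbf 1\to(\bigwedge^{2r}h^1A)(r)$. Say that $\theta$ *preserves* $t$ if the isomorphism induced by $\theta_A$ and $\theta_0$ carries $\omega(t)$ to $\omega'(t)$.

**Proposition 2.9.** *The isomorphisms $\theta$ preserve every Hodge class on every abelian variety over $k^{\mathrm{al}}$.*

*Proof.* By Proposition 2.7, the preserved classes form a $\mathbb Q$-algebra that contains the divisor classes. They are stable under pull-back by homomorphisms. For a family of Hodge classes $t$, the elements $\theta(\omega(t))$ and $\omega'(t)$ are sections of one vector bundle. So the set of points at which $t$ is preserved is Zariski closed.

The Hodge classes on an abelian variety isogenous to a power of an elliptic curve are generated by divisor classes, and so are preserved. By (2.8c) and density, the Weil classes on varieties of split Weil type are preserved. By (2.8b), so are all Hodge classes on varieties of CM-type. By (2.8a) and density, so are all Hodge classes. ∎

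*Proof of Theorem 2.4.* After a finite étale covering of $S$, any object of $\mathsf{AV}(S)$ is a direct summand of a sum of objects
$$h^1A_1\otimes\dots\otimes h^1A_n(m).$$
Proposition 2.7 gives an isomorphism $\theta\colon\omega\to\omega'$ on these objects. At a closed point, polarizations identify a morphism between two of them with a Hodge class on a product of abelian varieties. By Proposition 2.9, $\theta$ commutes with all such morphisms.

Consequently $\theta$ passes to direct summands and is independent of the presentation. It therefore descends to $S$, and it commutes with tensor products and base change. The functors $\omega_{\mathrm{dR}}$ and $\omega_{\mathrm{Hdg}}$ are not isomorphic, by Theorem 1.6. ∎

**Notes.** The proof of Proposition 2.9 follows Deligne 1982 and André 1992, with density of isogeny classes in place of Deligne's Principle B. Blasius (1994) used Deligne's method in a similar way for the $p$-adic comparison isomorphism.

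### Characterizing $P^{\mathsf{AV}}$ and $P^{\mathsf{CM}}\to P^{\mathsf{Art}}$

**Lemma 2.10.** *The fibre functors $\omega_{\mathrm{dR},k}$ and $\omega_{\mathrm{Hdg},k}$ on $\mathsf{AV}(k)$ are isomorphic, by an isomorphism that is the identity on Artin motives.*

*Proof.* We must split the Hodge filtration compatibly with tensor products. As $k$ is countable, $\mathsf{AV}(k)$ is the union of an increasing sequence of finitely generated Tannakian subcategories. On the $n$th of these, the splittings form a torsor under the unipotent radical $U_n$ of the parabolic subgroup stabilizing the filtration (Saavedra Rivano 1972, IV §2). The maps $U_{n+1}\to U_n$ are surjective, and torsors under unipotent groups over $k$ are trivial. So a splitting exists at the first stage and extends from each stage to the next. ∎

Now take $k=\mathbb Q$, and let $\omega_{\mathrm B}$ be the Betti fibre functor. An algebraic fibre functor $\omega$ defines a $G^{\mathsf{AV}}$-torsor
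$$P(\omega)=\mathcal{I}som^\otimes(\omega_{\mathrm B},\omega_{\mathbb Q}).$$
Restricting to CM motives and to Artin motives, and using (2.3), we obtain morphisms of torsors $P(\omega)\to P^{\mathsf{CM}}(\omega)\to P^{\mathsf{Art}}$.

**Theorem 2.11.** *For every algebraic fibre functor $\omega$ over $\mathbb Q$, there is an isomorphism*
$$\big(P(\omega)\to P^{\mathsf{CM}}(\omega)\to P^{\mathsf{Art}}\big)\ \approx\ \big(P^{\mathsf{AV}}\to P^{\mathsf{CM}}\to P^{\mathsf{Art}}\big)$$
*that is the identity on $P^{\mathsf{Art}}$. In particular:*

*(a) a $G^{\mathsf{AV}}$-torsor is isomorphic to $P^{\mathsf{AV}}$ if and only if its fibre functor extends to an algebraic fibre functor;*

*(b) among the uncountably many isomorphism classes of liftings of $P^{\mathsf{Art}}$ to a $G^{\mathsf{CM}}$-torsor, exactly one comes from an algebraic fibre functor, namely that of $P^{\mathsf{CM}}\to P^{\mathsf{Art}}$.*

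*Proof.* Theorem 2.4 and Lemma 2.10 give an isomorphism $\omega_{\mathbb Q}\to\omega_{\mathrm{dR},\mathbb Q}$. It respects the identification in (2.3), because the isomorphism in Theorem 2.4 commutes with base change. Conversely, $P^{\mathsf{AV}}=P(\omega_{\mathrm{dR}})$. ∎

## 3. Periods of arbitrary varieties

In this section $k$ is any subfield of $\mathbb C$.

### Motivic local systems

**3.1.** Let $\mathsf{MM}(k)$ be Nori's Tannakian category of mixed motives (Huber and Müller-Stach 2017, Chapter 9). Its effective version is the universal $\mathbb Q$-linear abelian category, with a faithful exact Betti realization, that receives the objects $h^n(Y,Z)$, for $Z$ closed in a $k$-variety $Y$, together with their pull-back and boundary maps. One obtains $\mathsf{MM}(k)$ by inverting $\mathbb Q(-1)=h^1(\mathbb G_m)$.

We use the following facts about the relative theory (Ivorra and Morel 2024; Terenzi 2024; Tubach 2025).

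(a) There are stable symmetric monoidal $\infty$-categories $D(Y)$ of Nori motives over the $k$-varieties $Y$, equipped with the six operations. These commute with a conservative Betti realization.

(b) There is a t-structure on $D(Y)$ for which the Betti realization is t-exact, the target having its ordinary t-structure.

(c) $D(k)=D^b(\mathsf{MM}(k))$. Writing $p\colon Y\to\operatorname{Spec}k$ for the structure map, the presheaf of commutative algebras $Y\mapsto p_*\mathbf 1$ computes the motives $h^n(Y,Z)$, with their pull-backs, boundary maps and products.

For a base $S$, let $\mathsf{MM}(S)$ be the category of objects in the heart whose Betti realization is a local system. By (a) and (b), it is a rigid abelian tensor category, closed under extensions in $D(S)$.

An *Artin neighbourhood* is a base obtained from the spectrum of a finite extension of $k$ by a sequence of elementary fibrations. Every base has an étale covering by Artin neighbourhoods (SGA 4, XI 3.3).

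**Lemma 3.2.** *If $S$ is an Artin neighbourhood, then $D^b(\mathsf{MM}(S))\to D(S)$ is fully faithful.*

*Proof.* By the usual effaceability criterion, it suffices to prove the following. For $V,W$ in $\mathsf{MM}(S)$ and $n>0$, every $c\colon V\to W[n]$ in $D(S)$ is killed by a monomorphism $W\to W'$ in $\mathsf{MM}(S)$. This holds over a field by (3.1c). Let $f\colon S\to T$ be an elementary fibration, and assume it for $T$.

We may suppose that $V=\mathbf 1$. Indeed, suppose that $V^\vee\otimes W\to U$ is a monomorphism killing the adjoint of $c$. Then the push-out of $V\otimes V^\vee\otimes W\to V\otimes U$ along the evaluation map kills $c$.

Write $W_i=R^if_*W$. These objects lie in $\mathsf{MM}(T)$ and vanish for $i\ne0,1$, as can be checked on Betti realizations. So there is a triangle
$$W_0\to f_*W\to W_1[-1]\to W_0[1].$$

First, any map $V'\to W_0[m]$ with $m>0$ and $V'$ in $\mathsf{MM}(T)$ can be killed by a monomorphism $W\to W'$. To see this, kill it by a monomorphism $W_0\to U$ over $T$, and push out $f^*W_0\to f^*U$ along $f^*W_0\to W$. The map $W_0\to W_0'$ then factors through $U$.

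Apply this to the boundary map $W_1\to W_0[2]$. The map $W_1[-1]\to W_1'[-1]$ now lifts to $f_*W'$. By adjunction we get a map $f^*W_1\to W'[1]$, that is, an extension
$$0\to W'\to W''\to f^*W_1\to0.$$
Its class is killed by $W'\to W''$, and so $W_1\to W_1''$ is zero. The image of $c$ in $\operatorname{Hom}(\mathbf 1,f_*W''[n])$ therefore comes from a map $\mathbf 1\to W_0''[n]$. By the preceding paragraph, a further monomorphism kills it. ∎

**Notes.** This is the argument of Beilinson 1987, carried out for motives. Artin neighbourhoods play a similar role in Ayoub 2022, where the motivic Galois group is recovered from local systems of geometric origin.

### Characterizing $P^{\mathsf{MM}}$

Let $P^{\mathsf{MM}}=\mathcal{I}som^\otimes(\omega_{\mathrm B}\otimes k,\omega_{\mathrm{dR}})$ be the period torsor of $\mathsf{MM}(k)$. The *Kummer motive* is the extension
$$0\to\mathbf 1\to\mathcal K\to\mathbb Q(-1)\to0$$
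in $\mathsf{MM}(\mathbb G_m)$ that is split at $1$ and whose class induces the identity map $\mathbb Q(-1)\to h^1(\mathbb G_m)$.

**Definition 3.3.** Let $\omega$ be a $k$-valued fibre functor on $\mathsf{MM}(k)$. A *Gauss–Manin connection* on $\omega$ is an extension of it to exact tensor functors
$$\omega_S\colon\mathsf{MM}(S)\to\{\text{vector bundles with integrable connection on }S/k\},$$
compatible with pull-back as in (2.2). It is *nondegenerate* if the extension of connections $\omega(\mathcal K)$ does not split.

The de Rham realization is the basic example; for it, the class of $\omega(\mathcal K)$ is $dx/x$. In the definition, the connections need not be regular, and nothing is assumed about their monodromy or about direct images.

**Theorem 3.4.** *A nondegenerate Gauss–Manin connection on a fibre functor $\omega$ determines an isomorphism of tensor functors $\omega\to\omega_{\mathrm{dR}}$ on $\mathsf{MM}(k)$. Thus every torsor whose fibre functor has such a connection is isomorphic to $P^{\mathsf{MM}}$.*

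*Proof.* Put $C(S)=D^b(\mathsf{MM}(S))$, regarded as a stable $\infty$-category. There are exact symmetric monoidal functors, compatible with pull-back,
$$D(S)\xleftarrow{\ a\ }C(S)\xrightarrow{\ b\ }D(\mathcal D_S).$$
Here $D(\mathcal D_S)$ is the derived category of $\mathcal D$-modules on $S/k$, and $b$ is induced by $\omega_S$.

Let $R(S)$ be the value at $\mathbf 1$ of the right adjoint of $p^*\colon\operatorname{Ind}C(k)\to\operatorname{Ind}C(S)$. This is a presheaf of commutative algebras in $\operatorname{Ind}D(k)$. Apply $a$ and $b$ to the counit $p^*R(S)\to\mathbf 1$. By adjunction, we obtain morphisms of presheaves of commutative algebras
$$\omega(p_*\mathbf 1)\xleftarrow{\ \alpha\ }\omega(R(S))\xrightarrow{\ \beta\ }R\Gamma_{\mathrm{dR}}(S/k).$$

By Lemma 3.2, $\alpha$ is an isomorphism on Artin neighbourhoods. It therefore becomes an isomorphism after étale hypersheafification. As $R\Gamma_{\mathrm{dR}}$ is an étale hypersheaf, $\beta$ factors canonically through a morphism of presheaves of commutative algebras
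$$\theta\colon\omega(p_*\mathbf 1)\to R\Gamma_{\mathrm{dR}}(S/k).$$

De Rham cohomology satisfies $h$-descent, and the smooth varieties form a basis for the $h$-topology. So for an arbitrary variety $Y$, the complex $R\Gamma_{\mathrm{dR}}(Y/k)$ is the limit of $R\Gamma_{\mathrm{dR}}(S/k)$ over the maps $S\to Y$ from bases. Hence $\theta$ extends to all varieties. Taking homotopy fibres, we obtain maps
$$\theta\colon\omega(h^n(Y,Z))\to H^n_{\mathrm{dR}}(Y,Z)\tag{2}$$
compatible with pull-backs, boundary maps and products.

Consider the abelian category of pairs consisting of an effective motive $M$ and a $k$-linear map $\omega(M)\to\omega_{\mathrm{dR}}(M)$. Its forgetful functor to effective motives is faithful and exact, and (2) lifts the objects $h^n(Y,Z)$ and their maps to it. By Nori's universal property the forgetful functor has a section. In other words, (2) extends to a natural transformation $\omega\to\omega_{\mathrm{dR}}$ on effective motives. It respects tensor products, because every effective motive is a subquotient of a sum of objects $h^n(Y,Z)$.

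By construction, the map $\theta\colon\omega(\mathbb Q(-1))\to H^1_{\mathrm{dR}}(\mathbb G_m)$ is the class of the extension $\omega(\mathcal K)$. By nondegeneracy it is a nonzero map between lines. Hence $\theta$ extends to a morphism of tensor functors on $\mathsf{MM}(k)$. This category is rigid, and so $\theta$ is an isomorphism (Deligne and Milne 1982, 1.13). ∎

**Remark 3.5.** The hypotheses of Theorem 3.4 are stronger than those of Theorem 2.4, in that they involve both connections and extensions of motives. We do not know whether the analogue of Theorem 2.11 holds for all pure motives. The proof in §2 depends on Hecke correspondences and on the density of CM points, neither of which is available for a general family.
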